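# Very ampleness of adjoint bundles

Claude

*Autonomous unpublished manuscript*

## A restriction theorem for local volumes

**Abstract.** Let $X$ be an $n$-dimensional projective variety with isolated complete intersection singularities, $n\geq 3$. We prove that the sum of $K_X$ and $n+2$ ample divisors is very ample, provided that $n-2$ of them are free. Consequently $2K_X+9L$ is very ample for every ample divisor $L$ on a smooth threefold, and $9$ is optimal. The main tool is a restriction theorem for volumes of graded systems of ideals.

## 1. Introduction

Let $X$ be a smooth complex projective variety of dimension $n$ and $L$ an ample divisor on $X$. Fujita conjectured that $K_X+(n+1)L$ is free and that $K_X+(n+2)L$ is very ample. The first statement has recently been proved [O]. The second is known for surfaces [R] and is open for threefolds.

Distinct points can be separated by cutting down lc centers (see [AS], [Ft], [Ha]). To separate a tangent vector, one needs a non-reduced subscheme, so one must work with pairs that are not lc. The usual multiplicity bounds for lc centers are then unavailable.

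Fujino [Fn] developed restriction, vanishing and global generation theorems for such pairs. His global generation theorem rests on Castelnuovo–Mumford regularity and uses $n$ free ample divisors. We combine these techniques with a numerical restriction theorem, which holds however far the pair is from being lc.

The main result is the following.

**Theorem 1.1.** *Let $X$ be a projective variety of dimension $n\geq3$ with at most isolated complete intersection singularities. Let $L_1,\dots,L_4$ and $A_1,\dots,A_{n-2}$ be ample Cartier divisors, and assume that the $A_j$ are free. Then*
$$K_X+L_1+L_2+L_3+L_4+A_1+\dots+A_{n-2}$$
*is very ample.*

The number $n+2$ of summands is the one predicted by Fujita, and $\mathbb P^n$ shows that it cannot be lowered. The $L_i$ need not have any sections, and $X$ need not be lc. On a threefold, only one of the five summands has to be free. Taking this summand to be $K_X+5L$ gives a statement with no freeness hypothesis.

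**Corollary 1.2.** *Let $X$ be a projective threefold with at most isolated complete intersection singularities and $L$ an ample Cartier divisor. Then $2K_X+mL$ is very ample for every $m\geq9$. This bound is optimal.*

For smooth threefolds, the method of Siu [S] and Demailly [De] gives $m\geq122$. Mixed forms of Fujita's conjecture have been studied for special varieties, for example in [Da].

We do not settle Fujita's very ampleness conjecture itself, even for threefolds. The last free summand is needed along curves, where our volume estimate does not apply (see Remark 3.6).

The cutting procedure follows Angehrn–Siu [AS], Kawamata [K] and Helmke [He]. Our use of the singularities already present is modelled on Helmke's deficit. Han [Ha] also avoids multiplicity estimates for lc centers. Theorem 2.3 is analogous to the adjunction inequality for normalized volumes of klt singularities (see [LZ]), but it needs no klt assumption.

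Section 2 contains the restriction theorem for volumes and its application to complete intersections. In Section 3 we prove Theorem 1.1 and derive its consequences. Section 4 is an appendix stating the known results that we use.

### 1.1. Notation and Conventions

We work over $\mathbb C$. Varieties are irreducible and reduced, and $\ell$ denotes length. We write *icis* for "at most isolated complete intersection singularities". A variety of dimension at least two with icis is normal and Gorenstein.

(i) A *weighted ideal* is a formal product $\mathfrak d=\prod\mathfrak c_i^{t_i}$ of non-zero ideal sheaves with $t_i\geq0$. The exponents are rational, except in the summands of Theorem 4.2.

(ii) Let $Y$ be normal and Gorenstein, and let $f:Y'\to Y$ be a log resolution with $\mathfrak c_i\mathcal O_{Y'}=\mathcal O_{Y'}(-F_i)$. The multiplier ideal of $\mathfrak d$ is
$$\mathcal J(\mathfrak d)=\mathcal J(Y,\mathfrak d)=f_*\mathcal O_{Y'}\Big(K_{Y'/Y}-\Big\lfloor\sum t_iF_i\Big\rfloor\Big).$$

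(iii) We write $\mathfrak d\succeq\mathfrak e$ if $v(\mathfrak d)\geq v(\mathfrak e)$ for every divisorial valuation $v$ with a center on $Y$. This implies $\mathcal J(\mathfrak d)\subset\mathcal J(\mathfrak e)$.

(iv) The index $k$ of a graded system runs over sufficiently divisible positive integers.

## 2. Volumes of Graded Systems

### 2.1. Definitions and an Example

**Definition 2.1.** Let $V$ be a variety of dimension $d\geq1$. A *graded system* $\mathfrak a_\bullet$ on $V$ consists of ideals $\mathfrak a_k$ of finite colength such that $\mathfrak a_k\mathfrak a_l\subset\mathfrak a_{k+l}$. We put $\mathfrak a_0=\mathcal O_V$ and
$$\operatorname{vol}(\mathfrak a_\bullet)=\lim_{k\to\infty}\frac{d!\,\ell(\mathcal O_V/\mathfrak a_k)}{k^d}.$$
The limit exists by Theorem 4.1. For a subvariety $Z$, we write $\mathfrak a_\bullet|_Z$ for the graded system $(\mathfrak a_k\mathcal O_Z)$. For $0\leq t\leq1$ we put
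$$\Phi_d(t)=\max_{t\leq s\leq1}s(1-s)^{d-1}.$$
This function is continuous, and it equals $t(1-t)^{d-1}$ for $t\geq1/d$.

**Example 2.2.** Let $V=\mathbb C^d$ with $d\geq 2$, let $S=(x_1=0)$, and let $\mathfrak a_k=\mathfrak m^{dk}$, where $\mathfrak m$ is the ideal of the origin. For $\mathfrak b_k=(\mathfrak a_k:x_1^k)$ we have
$$\operatorname{vol}(\mathfrak b_\bullet|_S)=(d-1)^{d-1}=\Phi_d(1/d)\operatorname{vol}(\mathfrak a_\bullet).$$
Thus the next theorem is sharp.

### 2.2. Restriction Theorem for Volumes

**Theorem 2.3.** *Let $V=\operatorname{Spec}R$ be a normal affine variety of dimension $d\geq2$, $S$ a prime divisor on $V$, and $\mathfrak a_\bullet$ a graded system. Let $0\neq g\in R$, and let $u>0$ and $0\leq t\leq1$ be rational numbers such that*
$$u\operatorname{ord}_Sg\geq1\qquad\text{and}\qquad g^{uk}\in\mathfrak a_{tk}.$$
*Put $\mathfrak b_k=(\mathfrak a_k:g^{uk})$. Then*
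$$\operatorname{vol}(\mathfrak b_\bullet|_S)\leq\Phi_d(t)\operatorname{vol}(\mathfrak a_\bullet).$$

The bound involves neither the multiplicity of $S$ nor the singularities of the divisor of $g$.

*Proof.* We have
$$(\mathfrak a_k:g^j)(\mathfrak a_{k'}:g^{j'})\subset(\mathfrak a_{k+k'}:g^{j+j'}).\tag{2.1}$$
Hence, for rational $0\leq\theta\leq1$, the ideals $(\mathfrak a_k:g^{\theta uk})$ form a graded system. Let $\nu(\theta)$ be the $d$-th root of its volume. Let $P$ be the prime ideal of $S$, and put $p=\operatorname{ord}_Sg$ and $\bar{\mathfrak b}_k=\mathfrak b_k\mathcal O_S$.

**Step 1.** Let $\mathfrak c=(\mathfrak a_k:g^j)$ with $0\leq j<uk$. We show that
$$\ell(R/\mathfrak c)-\ell(R/(\mathfrak c:g))\geq p\,\ell(\mathcal O_S/\bar{\mathfrak b}_k)-O(k^{d-2}),\tag{2.2}$$
where the error term is independent of $j$.

The left-hand side equals $\ell(R/(\mathfrak c+gR))$. Since $g$ lies in the symbolic power $P^{(p)}$, it is at least
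$$\ell\big(R/(\mathfrak c+P^{(p)})\big)=\sum_{i=0}^{p-1}\ell\Big(P^{(i)}\big/\big(P^{(i+1)}+P^{(i)}\cap\mathfrak c\big)\Big).$$

Choose $h_i\in R$ with $\operatorname{ord}_Sh_i=p-i$, vanishing at least as much as $g$ along every other component of the divisor of $g$. Since $R$ is normal, $w\mapsto h_iw/g$ maps $P^{(i)}$ into $R$. It induces an isomorphism from $P^{(i)}/P^{(i+1)}$ onto a non-zero ideal $J_i\subset\mathcal O_S$, which is independent of $j$ and $k$.

This map sends $P^{(i)}\cap\mathfrak c$ into $(\mathfrak c:g)\subset\mathfrak b_k$. So the $i$-th summand is at least
$$\ell\big(J_i/(J_i\cap\bar{\mathfrak b}_k)\big)=\ell(\mathcal O_S/\bar{\mathfrak b}_k)-\ell\big(\mathcal O_S/(J_i+\bar{\mathfrak b}_k)\big).$$
The last length is $O(k^{d-2})$, because $\dim\mathcal O_S/J_i\leq d-2$ and $\mathfrak b_k\supset\mathfrak a_{k_0}^{k/k_0}$ for a fixed $k_0$. This proves (2.2).

**Step 2.** Sum (2.2) over $\theta uk\leq j<uk$, multiply by $d!/k^d$, and let $k\to\infty$. Since $up\geq1$, we get
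$$\nu(\theta)^d-\nu(1)^d\geq d(1-\theta)\operatorname{vol}(\mathfrak b_\bullet|_S).$$
By (2.1) and the Minkowski inequality of Theorem 4.1,
$$\nu(\theta)\leq\theta\nu(1)+(1-\theta)\nu(0).$$
Substituting this, dividing by $1-\theta$ and letting $\theta\to1$ gives
$$\operatorname{vol}(\mathfrak b_\bullet|_S)\leq\nu(1)^{d-1}\big(\nu(0)-\nu(1)\big).$$

Finally, $g^{uk}\in\mathfrak a_{tk}$ implies
$$\mathfrak a_{(1-t)k}\subset\mathfrak b_k.\tag{2.3}$$
So $\nu(1)=(1-s)\nu(0)$ for some $s\in[t,1]$, and the theorem follows. ∎

### 2.3. Complete Intersections

The multiplicity of a threefold with icis can be arbitrarily large. Nevertheless, a point or a tangent vector is always detected by a graded system of bounded volume.

**Proposition 2.4.** *Let $Y$ be a quasi-projective threefold with icis. Let $\xi\subset Y$ be a subscheme of length $\sigma+1$, where $\sigma\in\{0,1\}$, and let $\mathfrak q$ be its ideal. Then there are a graded system $\mathfrak a_\bullet$ on $Y$ and rational numbers $0<c<1$ and $0<\rho<3.1$ such that*

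1. $\mathfrak q^{\rho k}\subset\mathfrak a_k$,
2. $\mathcal J(\mathfrak q^\sigma\mathfrak a_k^{c/k})\subset\mathfrak q$,
3. $\operatorname{vol}(\mathfrak a_\bullet)<28$.

*Proof.* By (1), the ideals to be constructed are trivial away from $\xi$. So we may shrink $Y$ around $\xi$ and assume that $Y$ is closed in $\mathbb A^N$.

Take general elements $g_N,\dots,g_4$ of a finite-dimensional vector space generating the ideal of $Y$. They generate this ideal on an affine neighbourhood $V_N$ of $\xi$. Put $V_{d-1}=V_d\cap(g_d=0)$.

Each $V_d$ is smooth outside $Y$ by Bertini's theorem, and it is smooth at the smooth points of $Y$. So it has icis and is normal. After shrinking, we have a chain of normal Gorenstein affine varieties
$$V_N\supset V_{N-1}\supset\dots\supset V_3=Y.$$
We denote the ideal of $\xi$ on each of them by $\mathfrak q$.

Fix a small rational $\eta>0$, and put $\rho_d=d-\sigma+\eta$ and $c=(N-\sigma)/\rho_N$. By descending induction, we construct a graded system on $V_d$ that satisfies (1) with $\rho=\rho_d$, satisfies (2), and has volume at most
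$$(\sigma+1)(d-\sigma)^d+o(1)\qquad(\eta\to0).$$

On the smooth variety $V_N$, take $\mathfrak a_k=\mathfrak q^{\rho_Nk}$. Then (2) is Skoda's inclusion $\mathcal J(\mathfrak q^N)\subset\mathfrak q$ (see [L, Section 9.6]). The volume is $(\sigma+1)\rho_N^N$, because $\xi$ is a local complete intersection in $V_N$.

Suppose that $\mathfrak a_\bullet$ has been constructed on $V_d$. Put $g=g_d$ and $\mathfrak b_k=(\mathfrak a_k:g^k)$, and take $\mathfrak b_\bullet|_{V_{d-1}}$. Since $g\in\mathfrak q$, we have $\mathfrak q^{(\rho_d-1)k}\subset\mathfrak b_k$, which is (1). Property (2) follows from Theorem 4.3:
$$\mathcal J(V_{d-1},\mathfrak q^\sigma\mathfrak b_k^{c/k})\subset\mathcal J(V_d,(g)^c\mathfrak q^\sigma\mathfrak b_k^{c/k})\mathcal O_{V_{d-1}}\subset\mathcal J(V_d,\mathfrak q^\sigma\mathfrak a_k^{c/k})\mathcal O_{V_{d-1}}\subset\mathfrak q.$$

We also have $g^k\in\mathfrak q^k\subset\mathfrak a_{k/\rho_d}$. So Theorem 2.3 applies with $u=1$ and $t=1/\rho_d$. The volume bound follows from the continuity of $\Phi_d$ and the identity
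$$\Phi_d\Big(\frac1{d-\sigma}\Big)(d-\sigma)^d=(d-1-\sigma)^{d-1}.$$

For $d=3$, the bound is $27+o(1)$ if $\sigma=0$ and $16+o(1)$ if $\sigma=1$. We conclude by taking $\eta$ small. ∎

## 3. Adjoint Bundles

### 3.1. A Cutting Lemma

In this subsection and the next, $Y$ is a projective threefold with icis, and $L=L_1+\dots+L_4$ is a sum of four ample Cartier divisors. Put $H=L/4$. Then
$$H^{\dim Z}\cdot Z\geq1$$
for every positive-dimensional subvariety $Z$.

We say that $\mathfrak d=\prod\mathfrak c_i^{t_i}$ *has cost* $\gamma$ if there are Cartier multiples $m_iH$ such that each $\mathfrak c_i\otimes\mathcal O_Y(m_iH)$ is globally generated and $\sum t_im_i\leq\gamma$.

Let $\xi$ be a finite subscheme, $M$ a Cartier divisor, and $\lambda$ a non-zero linear form on $H^0(\xi,M|_\xi)$. We call $\mathfrak d$ *null* if $\lambda$ vanishes on the image of $\mathcal J(\mathfrak d)\otimes\mathcal O_Y(M)$ in $M|_\xi$. If $\mathfrak d$ is null and $\mathfrak d'\succeq\mathfrak d$, then $\mathfrak d'$ is null.

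Finally, we put
$$W(\mathfrak d)=\operatorname{Supp}\big(\mathcal J(\mathfrak d^{1-\varepsilon})/\mathcal J(\mathfrak d)\big)\qquad(0<\varepsilon\ll1),$$
with its reduced structure.

**Lemma 3.1.** *Let $\mathfrak d$ be null, and put $W=W(\mathfrak d)$. Let $\mathfrak e$ be a weighted ideal, $\mathfrak b_\bullet$ a graded system, and $0<c<1$ a rational number such that $\mathfrak e(\mathfrak d\,\mathfrak b_k^{1/k})^c$ is null for all $k$. Let $\beta>0$ be rational. Then there are $k$, an ideal $\mathfrak c\subset\mathfrak b_k+\mathcal I_W$, and a rational number $0<c'<1$ such that*

1. *$\mathfrak c^{1/k}$ has cost $\beta$;*
2. *the zero set $V(\mathfrak c)$ lies in $W$ and contains no positive-dimensional irreducible component $Z$ of $W$ with $\operatorname{vol}(\mathfrak b_\bullet|_Z)<\beta^{\dim Z}$;*
3. *$\mathfrak e\big(\mathfrak d\,(\mathfrak b_k+\mathcal I_W)^{1/k}\big)^{c'}$ is null.*

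*Proof.* Take $k$ large. Let $\mathfrak c$ be the base ideal of the space of sections of $\beta kH$ that lie in $\mathfrak b_k+\mathcal I_W$. Then (1) holds. Since $\mathcal I_W\otimes\mathcal O_Y(\beta kH)$ is globally generated, $V(\mathfrak c)\subset W$.

Let $Z$ be as in (2). Choose a rational $0<\beta'<\beta$ with $\operatorname{vol}(\mathfrak b_\bullet|_Z)<\beta'^{\dim Z}$. By counting dimensions on $Z$ and applying Serre vanishing, we find a section of $\beta'kH$ that lies in $\mathfrak b_k+\mathcal I_Z$ and is non-zero on $Z$. Multiply it by a section of $(\beta-\beta')kH$ that vanishes on all the other components of $W$ but not on $Z$. The product lies in $\mathfrak b_k+\mathcal I_W$ and is non-zero on $Z$. This proves (2).

Now fix $k$ and a rational $c_0\in(c,1)$, and put $b=(c_0-c)/k$. We claim that
$$\mathcal J(\mathfrak d^{c'}\mathcal I_W^{\,b})\subset\mathcal J(\mathfrak d)\tag{3.1}$$
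for $c'\in(c_0,1)$ close to $1$. We check the condition defining $\mathcal J(\mathfrak d)$ along each prime divisor $E$ on a log resolution of $\mathfrak d$ and $\mathcal I_W$.

- If $E$ maps into $W$, then $c'\operatorname{ord}_E\mathfrak d+b\operatorname{ord}_E\mathcal I_W\geq\operatorname{ord}_E\mathfrak d$ for $c'$ close to $1$. There are only finitely many such $E$.
- Otherwise, the condition holds because $\mathcal J(\mathfrak d^{c'})=\mathcal J(\mathfrak d)$ outside $W$.

By Theorem 4.2, the multiplier ideal of the weighted ideal in (3) is
$$\sum_{0\leq a\leq c'}\mathcal J\big(\mathfrak e\,\mathfrak d^{c'}\mathfrak b_k^{a/k}\mathcal I_W^{(c'-a)/k}\big).$$
The summands with $a\geq c$ lie in $\mathcal J\big(\mathfrak e(\mathfrak d\,\mathfrak b_k^{1/k})^c\big)$. Those with $a<c$ lie in $\mathcal J(\mathfrak d)$ by (3.1). Since $\lambda$ vanishes on both ideals, we get (3). ∎

### 3.2. Threefolds

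**Theorem 3.2.** *Let $Y$ and $L$ be as above.*

(a) *The divisor $K_Y+L$ is free.*

(b) *Let $\pi:Y\to\mathbb P^r$ be a finite morphism and $A$ the pull-back of a hyperplane. Let $\xi$ be a subscheme of length two contained in a scheme-theoretic fiber of $\pi$. Then*
$$H^0(Y,K_Y+L+A)\to H^0\big(\xi,(K_Y+L+A)|_\xi\big)$$
*is surjective.*

For smooth $Y$, part (a) is known (see [EL], [K], [He]). We need it for arbitrary icis.

*Proof.* In case (a), let $\xi$ be a point $x$, and put $\sigma=0$ and $M=K_Y+L$. In case (b), put $\sigma=1$ and $M=K_Y+L+A$. Let $\mathfrak q$ be the ideal of $\xi$.

Suppose that $H^0(Y,M)\to H^0(\xi,M|_\xi)$ is not surjective. Take a non-zero linear form $\lambda$ that vanishes on its image.

**Step 1.** We prove the following three statements.

- (i) The trivial weighted ideal is not null.
- (ii) If $\mathfrak d$ has cost less than $4$ and $\mathfrak q^\sigma\mathfrak d$ is null, then $\mathfrak d$ is null.
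- (iii) In case (b), suppose that $\mathfrak d$ and $\mathfrak d\mathfrak c^a$ have cost less than $4$ and that $\dim V(\mathfrak c)\leq1$. If $\mathfrak d\mathfrak c^a$ is null, then $\mathfrak d$ is null.

For (i), note that $\mathcal O_Y/\mathcal J(\mathcal O_Y)$ has finite support. By Theorem 4.4, $H^0(Y,M)$ surjects onto its twist by $M$. If the trivial weighted ideal were null, $\lambda$ would factor through this twist and would be zero.

Statement (ii) is trivial in case (a). In case (b), let $p=\pi(\xi)$ and $I=\mathfrak m_p\mathcal O_Y$. Then $I\subset\mathfrak q$, the ideal $I$ has finite colength, and $I\otimes\mathcal O_Y(A)$ is globally generated. So $I\mathfrak d$ is null, and Theorem 4.4 gives
$$H^1\big(Y,\mathcal J(I\mathfrak d)\otimes\mathcal O_Y(M)\big)=0.$$
Therefore the global sections of $\mathcal J(\mathfrak d)\otimes\mathcal O_Y(M)$ surject onto the finite length sheaf $(\mathcal J(\mathfrak d)/\mathcal J(I\mathfrak d))\otimes\mathcal O_Y(M)$. The form induced by $\lambda$ on this sheaf is thus zero, which proves (ii).

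For (iii), put
$$\mathcal F=\big(\mathcal J(\mathfrak d)/\mathcal J(\mathfrak d\mathfrak c^a)\big)\otimes\mathcal O_Y(M).$$
Its support has dimension at most one, and $H^1(Y,\mathcal F(-A))=0$ by Theorem 4.4. So $\pi_*\mathcal F$ is $0$-regular, hence globally generated. In particular,
$$H^0(Y,\mathcal F)\to H^0(Y,\mathcal F/I\mathcal F)$$
is surjective.

By Theorem 4.4 again, every section of $\mathcal F$ lifts to $\mathcal J(\mathfrak d)\otimes\mathcal O_Y(M)$. Since $\mathfrak d\mathfrak c^a$ is null and $I\subset\mathfrak q$, the form $\lambda$ induces a form on $\mathcal F/I\mathcal F$. This form vanishes on the images of global sections, so it is zero. Hence $\mathfrak d$ is null.

**Step 2.** We construct a null weighted ideal and cut its two-dimensional centers.

Take $\mathfrak a_\bullet$, $c$ and $\rho$ from Proposition 2.4, and put $\alpha=3.04$. Since $\alpha^3>28$, for large divisible $l$ there is a non-zero section $g$ of $\alpha lH$ that lies in $\mathfrak a_l$. Let $\mathfrak g$ be the ideal of its divisor.

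By Proposition 2.4 (2), $\mathfrak q^\sigma\mathfrak g^{c/l}$ is null. So $\mathfrak g^{c/l}$ is null by (ii). Let $t$ be the smallest number such that
$$\mathfrak d=\mathfrak g^{t/l}$$
is null. It is a rational jumping number, and $0<t\leq c$ by (i). The weighted ideal $\mathfrak d$ has cost $\alpha t$.

Put $W=W(\mathfrak d)$ and $\mathfrak b_k=(\mathfrak a_k:\mathfrak g^{tk/l})$. Then
$$\mathfrak q^\sigma(\mathfrak d\,\mathfrak b_k^{1/k})^c\succeq\mathfrak q^\sigma\mathfrak a_k^{c/k},$$
so the left-hand side is null.

If $S\subset W$ is an irreducible surface, then $(t/l)\operatorname{ord}_Sg$ is a positive integer. Also $\mathfrak g^{tk/l}\subset\mathfrak a_{tk}$. We apply Theorem 2.3 on an affine neighbourhood of $\xi$ where $\mathfrak g$ is principal, and obtain
$$\operatorname{vol}(\mathfrak b_\bullet|_S)\leq28\,\Phi_3(t).$$
If $S$ misses $\xi$, this volume is zero.

Since $\Phi_3(t)\leq\min\{4/27,(1-t)^2\}$, we have
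$$\alpha t+\sqrt{28\,\Phi_3(t)}\leq3.04\,t+\min\{2.04,\ 5.3(1-t)\}<4.$$
For the last inequality, use the first entry of the minimum when $t\leq0.62$ and the second otherwise. Hence there is a rational $\beta>\sqrt{28\,\Phi_3(t)}$ with
$$\alpha t+\beta<4.\tag{3.2}$$

Lemma 3.1 now gives $k$, an ideal $\mathfrak c\subset\mathfrak b_k+\mathcal I_W$, and $c'<1$ such that $\dim V(\mathfrak c)\leq1$, the weighted ideal $\mathfrak c^{1/k}$ has cost $\beta$, and
$$\mathfrak q^\sigma\big(\mathfrak d\,(\mathfrak b_k+\mathcal I_W)^{1/k}\big)^{c'}\ \text{ is null.}\tag{3.3}$$

**Step 3.** We finish case (b). By (3.3), $\mathfrak q(\mathfrak d\,\mathfrak c^{1/k})^{c'}$ is null. By (3.2) and (ii), so is $(\mathfrak d\,\mathfrak c^{1/k})^{c'}$. By (iii), so is $\mathfrak d^{c'}$. This contradicts the minimality of $t$.

**Step 4.** We finish case (a). Here "null" means "not klt at $x$", so $Y$ is klt at $x$ by (i). By Theorem 4.4, it suffices to find a weighted ideal of cost less than $4$ whose non-klt locus has $x$ as an isolated point.

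Fix a rational $c_1\in(c',1)$, and put
$$\mathfrak d_s=(\mathfrak d\,\mathfrak c^{s/k})^{c_1}.$$
The weighted ideal $\mathfrak d_0$ is not null, while $\mathfrak d_1$ is null by (3.3). Let $s\in(0,1]$ be the smallest value for which $\mathfrak d_s$ is null. Then $(Y,\mathfrak d_s)$ is lc at $x$. Near $x$, the set $W'=W(\mathfrak d_s)$ is the union of its lc centers, and it lies in $V(\mathfrak c)$.

Put $r_0=\rho(1-t)(1-s)$, and fix a small rational $\delta>0$. We claim that there are rational numbers $r>0$ and $0<c_2<1$ such that

- $(\mathfrak d_s\mathfrak m_x^r)^{c_2}$ is null, and
- $r\operatorname{mult}_xC<r_0+\delta$ for every irreducible curve $C\subset W'$ through $x$.

If $x$ is an lc center, then every small $r>0$ works, with $c_2$ close to $1$.

Otherwise, each such curve $C$ is a minimal lc center at $x$, so it is smooth at $x$ by Theorem 4.5. Take $r=r_0+\delta/2$. By (2.3) and Proposition 2.4 (1), we have $\mathfrak m_x^{\rho(1-t)k}\subset\mathfrak b_k$. Therefore
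$$\mathfrak d_s\mathfrak m_x^r\succeq\big(\mathfrak d\,(\mathfrak b_k+\mathcal I_W)^{1/k}\big)^{c_1},$$
and $c_2=c'/c_1$ works by (3.3). This proves the claim.

Apply Lemma 3.1 to $\mathfrak d_s$, with trivial $\mathfrak e$, the graded system $(\mathfrak m_x^{rj})_j$, and $r_0+\delta$ in place of $\beta$. We get a null weighted ideal
$$(\mathfrak d_s\,\mathfrak c_2^{1/k_2})^{c_3},\qquad c_3<1,$$
such that $V(\mathfrak c_2)\subset W'$ contains no curve through $x$. Since $\mathfrak d_s^{c_3}$ is klt at $x$, the point $x$ is isolated in the non-klt locus of this weighted ideal. Its cost is at most
$$\alpha t+\beta s+\rho(1-t)(1-s)+\delta\leq\max\{\alpha t+\beta,\ \alpha t+\rho(1-t)\}+\delta.$$
By (3.2) and $\alpha,\rho<3.1$, this is less than $4$ for small $\delta$. This is the required contradiction. ∎

### 3.3. Proof of the Main Theorem

**Lemma 3.3.** *Let $X$ be a projective variety of dimension at least $4$ with icis. Let $\pi:X\to\mathbb P^r$ be finite, and let $\xi$ be a subscheme of a fiber $\pi^{-1}(p)$. Let $X'$ be the pull-back of a general hyperplane through $p$. Then $X'$ is a variety with icis containing $\xi$, and*
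$$H^0(X,K_X+X'+N)\to H^0(X',K_{X'}+N|_{X'})$$
*is surjective for every ample Cartier divisor $N$.*

*Proof.* By Bertini's theorem, $X'$ is smooth outside a finite set. It is a local complete intersection, so it is normal. Being ample, it is connected, hence irreducible.

Since $\mathcal O_X/\mathcal J(\mathcal O_X)$ has finite support, Theorem 4.4 gives $H^1(X,K_X+N)=0$. The surjectivity follows by adjunction. ∎

*Proof of Theorem 1.1.* Put $M=K_X+\sum L_i+\sum A_j$, and let $\pi_j$ be the finite morphism defined by $|A_j|$.

**Step 1.** We show that $M-A_j$ is free for every $j$. Given $x\in X$, apply Lemma 3.3 successively to the restrictions of the $n-3$ morphisms $\pi_i$ with $i\neq j$. We reach a threefold $Y\ni x$ with icis such that every section of $K_Y+\sum L_i|_Y$ extends to a section of $M-A_j$. By Theorem 3.2 (a), one of these sections is non-zero at $x$.

**Step 2.** Let $\xi\subset X$ be a subscheme of length two. We must show that $H^0(X,M)\to H^0(\xi,M|_\xi)$ is surjective.

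Suppose first that, for some $j$, the subscheme $\xi$ lies in no fiber of $\pi_j$. Then $H^0(X,A_j)$ surjects onto $H^0(\xi,A_j|_\xi)$. We conclude by multiplying with a section of $M-A_j$ that vanishes nowhere on $\xi$.

Otherwise, $\xi$ lies in a fiber of every $\pi_j$. Applying Lemma 3.3 to $\pi_1,\dots,\pi_{n-3}$, we reach a threefold $Y\supset\xi$ with icis such that $H^0(X,M)$ surjects onto
$$H^0\Big(Y,K_Y+\sum L_i|_Y+A_{n-2}|_Y\Big).$$
Theorem 3.2 (b), applied to $\pi_{n-2}|_Y$, finishes the proof. ∎

### 3.4. Direct Consequences

*Proof of Corollary 1.2.* By Theorem 3.2 (a), both $K_X+4L$ and $A=K_X+5L$ are free. In particular, $A$ is ample. For $m\geq9$ we have
$$2K_X+mL=K_X+L+L+L+(m-8)L+A,$$
so Theorem 1.1 applies. For $(\mathbb P^3,\mathcal O(1))$, the divisor $2K_X+8L$ is trivial. ∎

The next corollary is the only place where [O] is used.

**Corollary 3.4.** *Let $X$ be a smooth projective variety of dimension $n\geq3$ and $L$ an ample divisor. Then $(n-1)K_X+mL$ is very ample for every $m\geq n^2$. This bound is optimal for every $n$.*

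*Proof.* By [O], $K_X+jL$ is free for all $j\geq n+1$. So $A=K_X+(n+2)L$ is ample and free. Theorem 1.1 applies to
$$(n-1)K_X+mL=K_X+(m-n^2+4)L+(n-2)A.$$
For $(\mathbb P^n,\mathcal O(1))$ and $m=n^2-1$, this divisor is trivial. ∎

The following is immediate from Theorem 1.1.

**Corollary 3.5.** *Let $X$ be a projective threefold with icis and $L$ an ample Cartier divisor. If $jL$ is free for some $j\geq 1$, then $K_X+mL$ is very ample for every $m\geq j+4$.*

**Remark 3.6.** The essential use of the last free summand is statement (iii) in the proof of Theorem 3.2, which removes the one-dimensional part of $W(\mathfrak d)$. To prove Fujita's conjecture for threefolds by this method, one would need a substitute for Theorem 2.3 along curves of large multiplicity. We do not have one.

## 4. Appendix

We state the known results used above.

**Theorem 4.1** (Cutkosky [C1], [C2]). *On a variety of dimension $d$, the limit in Definition 2.1 exists, and*
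$$\operatorname{vol}(\mathfrak a_\bullet\mathfrak b_\bullet)^{1/d}\leq\operatorname{vol}(\mathfrak a_\bullet)^{1/d}+\operatorname{vol}(\mathfrak b_\bullet)^{1/d}.$$

These papers treat local rings. The global statement follows by summing over the finitely many points involved and using the ordinary Minkowski inequality.

In the remaining statements, $Y$ is a normal Gorenstein variety.

**Theorem 4.2** (Summation formula, [T], [JM]). *For non-zero ideals $\mathfrak a$ and $\mathfrak b$, a weighted ideal $\mathfrak e$, and $t>0$,*
$$\mathcal J\big(\mathfrak e\,(\mathfrak a+\mathfrak b)^t\big)=\sum_{a+b=t,\ a,b\geq0}\mathcal J(\mathfrak e\,\mathfrak a^a\mathfrak b^b).$$

**Theorem 4.3** (Restriction of multiplier ideals, cf. [L, Section 9.5] and [Fn]). *Let $S=(g=0)$ be a normal prime Cartier divisor on $Y$. Let $\mathfrak e$ be a weighted ideal whose factors do not vanish identically on $S$. For $0\leq c<1$,*
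$$\mathcal J(S,\mathfrak e|_S)\subset\mathcal J(Y,(g)^c\mathfrak e)\,\mathcal O_S.$$

Indeed, on a log resolution $f:Y'\to Y$, write the log pull-back of $(Y,S,\mathfrak e)$ as $K_{Y'}+S'+\Theta$, where $S'$ is the strict transform of $S$. Relative Kawamata–Viehweg vanishing gives $R^1f_*\mathcal O_{Y'}(-\lfloor\Theta\rfloor-S')=0$. So $f_*\mathcal O_{Y'}(-\lfloor\Theta\rfloor)$ surjects onto $\mathcal J(S,\mathfrak e|_S)$, and it is contained in $\mathcal J(Y,(g)^c\mathfrak e)$.

**Theorem 4.4** (Nadel vanishing, [L, Section 9.4]). *Assume that $Y$ is projective. Let $B_i$ be Cartier divisors such that each $\mathfrak c_i\otimes\mathcal O_Y(B_i)$ is globally generated. If $N$ is Cartier and $N-\sum t_iB_i$ is ample, then*
$$H^q\Big(Y,\mathcal O_Y(K_Y+N)\otimes\mathcal J\Big(\prod\mathfrak c_i^{t_i}\Big)\Big)=0\qquad\text{for all }q>0.$$

**Theorem 4.5** (Kawamata [K]). *If $Y$ is klt at $x$ and $(Y,\mathfrak d)$ is lc at $x$, then a minimal lc center through $x$ is normal at $x$.*
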